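\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\law}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}

\title{A Universal Sketch for Symmetric Problems in Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f\in\Z^n$ be the frequency vector of a stream of length $\poly(n)$.
We study the \emph{symmetric} problems about $f$, those whose answer does not depend on the names of the items.
Frequency moments, entropy, distinct elements, and symmetric norms are examples.
Since the work of Indyk and Woodruff in 2005, one class of such problems after another has been solved by subsampling the items and hashing them into counters, as {\sf CountSketch} does.
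Each class has required its own proof that no other method does much better.

We give one proof for all of them.
There is an explicit table of counters, of which each update changes a single entry, with the following property.
Every symmetric problem that has a one-pass $S$-bit algorithm on turnstile streams of polynomial length can be solved from such a table of size $\poly(S,\log n)$.
The problem may be exact or approximate, may have a promise, and need not be smooth, monotone, or additive.
We also obtain
\begin{enumerate}
\item A sparsification theorem. On a randomly permuted input, every $S$-bit linear sketch is statistically close to a random sketch with only $O(S^9\log^2 n)$ distinct columns.
\item A zero-one law for approximating $\sum_i g(f_i)$ in one pass over an insertion stream. It covers every nonnegative $g$ with $g(0)=0$, including the nearly periodic functions left open by Braverman, Chestnut, Woodruff, and Yang (2016).
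\end{enumerate}
\end{abstract}

\section{Introduction}

Much of what one wants to know about a data stream concerns how often its items occur, regardless of what they are called.
A network operator watches the entropy of the traffic and the distribution of flow sizes.
A query optimizer needs the number of distinct values in a column and the size of a self-join.
The stream is usually too large to store, so these quantities must be computed from a small summary, and it is best if the summary can be built before the question is known~\cite{ksxw04,univmon}.

Formally, a vector $f\in\Z^n$ starts at zero and receives updates $f_i\gets f_i\pm1$.
This is a \emph{turnstile} stream.
It is \emph{strict} if no coordinate is ever negative, and it is an \emph{insertion} stream if every update is $+1$.
We write $m$ for a bound on $\|f\|_1$ at the end of the stream.
A problem is \emph{symmetric} if permuting the coordinates of $f$ does not change the set of correct answers.

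The main tool for these problems is the {\sf CountSketch} of Charikar, Chen, and Farach-Colton~\cite{ccf04}, which hashes the items into counters in order to find the $\ell_2$-heavy hitters.
Indyk and Woodruff~\cite{iw05} ran it on geometrically shrinking samples of the items and obtained nearly optimal algorithms for the frequency moments.
Alon, Matias, and Szegedy~\cite{ams99} had asked which other sums $\sum_ig(f_i)$ can be approximated in small space.
Braverman and Ostrovsky~\cite{bo10} answered the question for increasing $g$.
Braverman, Chestnut, Woodruff, and Yang~\cite{bcwy16} answered it for all $g$ outside a class that they named nearly periodic.
B{\l}asiok et al.~\cite{bbcky17} characterized the symmetric norms.
In each case the algorithm is subsampling followed by {\sf CountSketch}, so a single sketch serves the whole class; see also~\cite{bor15}.
More recently, Pettie and Wang~\cite{pw25} and Wang~\cite{w25} used L\'evy processes and harmonic analysis to sketch further sums, some of them nearly periodic.

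It is known that {\sf CountSketch} can be beaten.
For constant accuracy it finds heavy hitters with $O(\log^2n)$ bits, which is optimal when there are deletions~\cite{jst11}.
On insertion streams, Braverman, Chestnut, Ivkin, and Woodruff~\cite{bciw16} reduced this to $O(\log n\log\log n)$, and {\sf BPTree}~\cite{bptree} reduced it to $O(\log n)$.
These savings are logarithmic.
Nothing has ruled out a far larger saving on some symmetric problem outside the classes above.
The general theorem of Li, Nguyen, and Woodruff~\cite{lnw14} turns a turnstile algorithm into a linear sketch, but that sketch depends on the algorithm and has no known structure.

This leaves a basic question, which is the broadest form of Nelson's universal sketching problem~\cite{nelson}.
Is there one sketch that solves every symmetric problem that can be solved in small space?

\subsection{Our Contributions}

For one pass over a turnstile stream, we show that there is.
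The sketch, which we call CountTable, has one parameter $B$.
It puts the items in random order and divides them into buckets, each bucket taking a $1/B$ fraction of the items that remain.
It stores the total frequency of each of the $O(B\log n)$ buckets.
The data structure is essentially the multi-resolution counter array of Kumar, Sung, Xu, and Wang~\cite{ksxw04}, and it is close to the sketches of~\cite{iw05,w25}.
What is new is the following guarantee.

\begin{theorem}[Universal Sketch]\label{thm:main}
There is a constant $c$ such that the following holds for every constant $\eta>0$.
Suppose that a symmetric problem is solved with probability $p$ by a one-pass $S$-bit algorithm on turnstile streams of length $O((nm)^c)$.
Then it is solved with probability $p-\eta$ from the counters of CountTable with $B=O(S^9\log^{11}(nm))$.
The table and its random bits occupy $\poly(S,\log(nm))$ bits.
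If all inputs of the problem are nonnegative, the given algorithm need only be correct on strict turnstile streams.
\end{theorem}

Thus one table solves all the symmetric problems of polylogarithmic space complexity, and one table solves all those of subpolynomial complexity.
Conversely, a superpolylogarithmic lower bound against this table is a superpolylogarithmic lower bound against every turnstile algorithm.
Only the decoder depends on the problem.
As in~\cite{lnw14}, we do not bound the resources that the decoder uses after the stream has ended.

Here is the idea of the proof.
We may assume that the algorithm is a linear sketch $\sum_if_iz_i$, with columns $z_i$ in an abelian group of size about $2^S$.
By symmetry we may also permute $f$ at random.
Items that receive the same column can share a counter, so the goal is to reduce the number of distinct columns without changing the distribution of the sketch.

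Sampling the columns does not work.
Suppose that half of the columns are the integer $0$, half are $1$, and $f$ has $n/2$ ones.
The sketch is then $n/4\pm O(\sqrt n)$.
A sample of $B$ columns misjudges the fraction of ones by about $B^{-1/2}$, which moves the sketch by $n/\sqrt B$.
The sum of the columns has to be preserved exactly.

We therefore use the pigeonhole principle to find two disjoint sets of $O(S)$ columns with equal sizes and equal sums.
A fair coin chooses one set, and we overwrite the other set with a copy of it.
Our main tool, which we call the Doubling Inequality, says that among $N$ columns there is such a step whose error is $\poly(S)/N^2$, simultaneously for every input.
The equal sums and the fair coin together make the error a \emph{fourth} difference of the distribution of the sketch.
Each of the four differences contributes a factor $\poly(S)/\sqrt N$, because the other columns have already smoothed the distribution: its entropy cannot grow past $S$.
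Since $\sum_{N>B}N^{-2}\le 1/B$, we can go on doubling until only $\poly(S)$ columns of each multiplicity are left.

Several ingredients have precedents.
Doubling one half of a short relation and deleting the other half is used for degree-preserving graph sparsification~\cite{cgpssw18}.
We protect important columns by peeling off spanning sets, as Koutis~\cite{k14} does with spanners.
Entropy increments control the smoothness of random walks in~\cite{bdky15}.
Sparsifiers for linear codes~\cite{kps24} also reduce the number of distinct columns, but they approximate the weights of codewords, whereas we need closeness in total variation.

Theorem~\ref{thm:main} assumes that the given algorithm tolerates deletions.
We do not know whether it holds for all algorithms on insertion streams.
We do prove this for sums, and there we get an explicit criterion.
Let $g:\Z_{\ge0}\to\R_{\ge0}$ with $g(0)=0$, and write $g(f)=\sum_ig(f_i)$.
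Define $K_g(\eps,M)$ to be the least $K\ge1$, or $\infty$ if there is none, such that
\begin{align}
g(x')&\le(1+\eps)g(x)+K\,g(|x'-x|)&&\text{for }0\le x,x'\le M,\label{eq:A}\\
g(|y_1+\cdots+y_t|)&\le K\Big(\sum_{j=1}^t\sqrt{g(|y_j|)}\Big)^2&&\text{for }t,\ |y_j|,\ |y_1+\cdots+y_t|\le M,\label{eq:B}
\end{align}
where $x,x',y_j$ are integers.
Following~\cite{bcwy16}, call $g$ \emph{tractable} if, for every $\eps(m)=m^{-o(1)}$, a one-pass algorithm with $m^{o(1)}$ bits gives a $(1\pm\eps)$-approximation to $g(f)$, with probability $2/3$, whenever $n,\|f\|_1\le m$.

\begin{theorem}[Zero-One Law]\label{thm:law}
For every such $g$ the following are equivalent.
\begin{enumerate}
\item $g$ is tractable in insertion streams.
\item $K_g(\eps(M),M)=M^{o(1)}$ whenever $\eps(M)=M^{-o(1)}$.
\item $g$ is tractable in strict turnstile streams by means of CountTable with $B=m^{o(1)}$.
\end{enumerate}
\end{theorem}

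For example, let $g(x)$ be the reciprocal of the largest power of two dividing $x$.
This nearly periodic function needed a special algorithm in~\cite{bcwy16}.
It satisfies \eqref{eq:A} and \eqref{eq:B} with $K=1$.

\paragraph{Outline}
Section~\ref{sec:prelim} fixes the model and the notation.
Section~\ref{sec:main} describes the table and proves Theorem~\ref{thm:main} from three results that follow it.
These are the Doubling Inequality in Section~\ref{sec:doubling}, the reduction to linear sketches in Section~\ref{sec:linear}, and the derandomization in Section~\ref{sec:random}.
Section~\ref{sec:sums} proves Theorem~\ref{thm:law}.

\subsection{Preliminaries}\label{sec:prelim}

\begin{table}[t]
\centering
\begin{tabular}{|l|l||l|l|}\hline
$n$ & number of items & $G$ & abelian group of a sketch\\\hline
$m$ & bound on $\|f\|_1$ & $z_i$ & column of a sketch\\\hline
$S$ & space in bits & $\law(z,f)$ & law of the sketch of permuted $f$\\\hline
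$B$ & table parameter & $\nabla_x$ & $\delta_x-\delta_0$\\\hline
\end{tabular}
\caption{Recurring notation.}\label{tab:notation}
\end{table}

We assume $n,m\ge2$.
A \emph{problem} consists of a domain $\mathcal D\subseteq\{f\in\Z^n:\|f\|_1\le m\}$ and a set of correct answers for each $f\in\mathcal D$.
It is symmetric if the domain and these sets are invariant under permutations of the coordinates.
In particular, an answer cannot name an item.
Only the final vector of the stream has to lie in $\mathcal D$.

An \emph{$S$-bit algorithm}, for an integer $S\ge1$, is an automaton with at most $2^S$ states.
It may toss coins and may consult a read-only random string free of charge.
Its transitions and its output map are arbitrary.
An \emph{$S$-bit linear sketch} is a random choice, independent of $f$, of an abelian group $G$ with $|G|\le2^S$, columns $z_1,\ldots,z_n\in G$, and a randomized decoder.
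The decoder receives $\sum_if_iz_i$.

For $z\in G^N$ and $y\in\Z^N$, let $\law(z,y)$ be the distribution of $\sum_vy_{\kappa(v)}z_v$, where $\kappa$ is a uniformly random permutation of $[N]$.
It depends only on the multisets of entries of $z$ and $y$.
We write $\delta_x$ for the point mass at $x$ and $\nabla_x=\delta_x-\delta_0$.
The norm $\|\cdot\|_1$ on signed measures is invariant under translation, and it satisfies $\|\mu*\nu\|_1\le\|\mu\|_1\|\nu\|_1$.
A \emph{signed sum} has coefficients in $\{-1,0,1\}$.
Entropy $H$ and relative entropy $D$ are measured in nats.
Table~\ref{tab:notation} collects the main symbols.

\section{Universal sketch}\label{sec:main}

Algorithm~\ref{alg:table} is the whole streaming algorithm.
Since $n_{b+1}\le(1-1/B)n_b$, it has at most $1+B\ln n$ buckets.
The final counters lie in $[-m,m]$, so they can be kept modulo $2m+1$.

\begin{algorithm}[h]
\begin{algorithmic}
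\Procedure{CountTable}{$B$}
\State $n_1\gets n$
\State For $b=1,2,\ldots$, while $n_b>0$, set $w_b\gets\lceil n_b/B\rceil$, $n_{b+1}\gets n_b-w_b$, and $T_b\gets0$
\State Choose $h$ uniformly among the maps on $[n]$ with $|h^{-1}(b)|=w_b$ for all $b$
\State On the update $f_i\gets f_i\pm1$, set $T_{h(i)}\gets T_{h(i)}\pm1$
\State \Return $T_1,T_2,\ldots$
\EndProcedure
\end{algorithmic}
\caption{The universal sketch.}\label{alg:table}
\end{algorithm}

The bucket sizes are chosen so that the table can imitate any sketch with few distinct columns, whatever their multiplicities.

\begin{lemma}[Table Correctness]\label{lem:table}
Let $z\in G^n$ have at most $B$ distinct entries.
There are elements $\zeta_b\in G$ such that $\sum_bT_b\zeta_b$ has distribution $\law(z,f)$ for every $f$.
\end{lemma}
\begin{proof}
Give each distinct entry of $z$ a demand equal to its multiplicity, and process the buckets in order.
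When bucket $b$ is reached the total demand is $n_b$, so some entry has demand at least $\lceil n_b/B\rceil=w_b$.
Let $\zeta_b$ be that entry, and reduce its demand by $w_b$.
At the end every demand is zero.
Hence $(\zeta_{h(i)})_{i\in[n]}$ is a uniformly random rearrangement of $z$.
Finally, $\sum_bT_b\zeta_b=\sum_if_i\zeta_{h(i)}$.
\end{proof}

\subsection{Description of Sparsify}

The decoder reduces the number of distinct columns with the help of the following theorem, which is proved in Section~\ref{sec:doubling}.

\begin{theorem}[Doubling Inequality]\label{thm:doubling}
Let $|G|\le2^S$, $N\ge32S$, and $z\in G^N$.
There are distinct indices $p_1,\ldots,p_s,p'_1,\ldots,p'_s$, with $1\le s\le S+1$, that have the following property.
Obtain $z^+$ from $z$ by replacing each $z_{p'_j}$ with $z_{p_j}$, and obtain $z^-$ by replacing each $z_{p_j}$ with $z_{p'_j}$.
Then, for every $y\in\Z^N$,
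\[
\Big\|\tfrac12\law(z^+,y)+\tfrac12\law(z^-,y)-\law(z,y)\Big\|_1\le\frac{10^6s^4S^6}{N^2}.
\]
\end{theorem}

Algorithm~\ref{alg:sparsify} maintains a partition of $[n]$ into \emph{cells}.
All indices in a cell have the same column, and the size of each cell is a power of two.
The algorithm never looks at the stream.

\begin{algorithm}[h]
\begin{algorithmic}
\Procedure{Sparsify}{$z_1,\ldots,z_n$; $B_0$}
\State Make each index a cell of size $1$
\For{$\ell=0,1,\ldots,\lfloor\log_2n\rfloor$}
\While{there are $N>B_0$ cells of size $2^\ell$}
\State Apply Theorem~\ref{thm:doubling} to their $N$ columns, one per cell, to get $(p_j,p'_j)_{j\le s}$
\State Toss one fair coin
\State For each $j$, merge the cells $p_j$ and $p'_j$
\State Give the merged cell the column of $p_j$ on heads and that of $p'_j$ on tails
\EndWhile
\EndFor
\State \Return the resulting columns $\hat z_1,\ldots,\hat z_n$
\EndProcedure
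\end{algorithmic}
\caption{Reducing the number of distinct columns.}\label{alg:sparsify}
\end{algorithm}

\subsection{Sparsify correctness}

\begin{lemma}[Sparsify Correctness]\label{lem:sparsify}
Let $|G|\le2^S$, $B_0\ge32S$, and $L=1+\lfloor\log_2n\rfloor$.
The output $\hat z$ has at most $LB_0$ distinct entries, and for every $f\in\Z^n$,
\[
\|\E\law(\hat z,f)-\law(z,f)\|_1=O(LS^9/B_0).
\]
\end{lemma}
\begin{proof}
At the end there are at most $B_0$ cells of each of the $L$ sizes, which gives the first claim.

Consider one step, applied to the cells $C_1,\ldots,C_N$ of size $2^\ell$.
Let $\pi$ be the random permutation of $[n]$, and put $Y_v=\sum_{i\in C_v}f_{\pi(i)}$.
Condition on the values of $\pi$ outside these cells and on the multiset $\{Y_1,\ldots,Y_N\}$.
The cells have equal sizes, so $(Y_v)$ is then a uniformly random arrangement of that multiset.
The other indices add a fixed element to the sketch, and this element is the same before and after the step.
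By Theorem~\ref{thm:doubling} and convexity, the expected distribution after the step differs from the distribution before it by at most
\[
\frac{10^6s^4S^6}{N^2}=O(S^9)\sum_{N-2s<i\le N}\frac1{i^2}.
\]
The step reduces $N$ by $2s$, and $N-2s\ge B_0/2$.
So on every run of the algorithm these bounds add up to $O(S^9/B_0)$ for each $\ell$.
Sum the conditional expected changes over all steps and take expectations.
\end{proof}

\subsection{CountTable correctness}

\begin{theorem}[CountTable Correctness]\label{thm:linear}
If an $S$-bit linear sketch solves a symmetric problem with probability $p$, then CountTable with $B=O(\eta^{-1}S^9\log^2n)$ solves it with probability $p-\eta$, for any $\eta\in(0,1)$.
\end{theorem}
\begin{proof}
After the stream ends, draw the group, the columns $z$, and the decoder of the given sketch.
Run Sparsify with $B_0=\Theta(LS^9/\eta)$, and take $B\ge LB_0$.
Use Lemma~\ref{lem:table} to turn the counters into a sample from $\law(\hat z,f)$, and pass the sample to the decoder.

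A sample from $\law(z,f)$ would be the sketch of a random permutation of $f$.
By symmetry, the decoder would then give a correct answer for $f$ with probability at least $p$.
By Lemma~\ref{lem:sparsify}, our sample changes this probability by at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:reduction} below turns the algorithm into a linear sketch with $O(S\log(nm))$ bits.
Theorem~\ref{thm:linear} replaces that sketch with CountTable, and Lemma~\ref{lem:nisan} below bounds the storage for the random bits.
Each of the three steps can be made to lose at most $\eta/3$ in the success probability.
\end{proof}

\begin{corollary}
Suppose that each of $J\ge2$ symmetric real functions of $f$ has a $(1\pm\eps)$-approximation algorithm as in Theorem~\ref{thm:main}, with $S$ bits and $p=2/3$.
Then $O(\log J)$ independent tables, built without knowledge of the functions, give $(1\pm\eps)$-approximations to all of them with probability $2/3$.
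\end{corollary}
\begin{proof}
Take $\eta=1/20$, and output the median of the estimates for each function.
Chernoff's bound and a union bound finish the proof.
\end{proof}

\section{Doubling Inequality}\label{sec:doubling}

This section proves Theorem~\ref{thm:doubling}.
We first choose the indices, without reference to $y$.
Some columns are set aside in pairs, and their only role is to smooth the distribution.
For an ordered pair of indices $t=(v,v')$, call $d_t=z_v-z_{v'}$ its \emph{difference}.
Let $k=\lfloor N/(16S)\rfloor$, so that $k\ge N/(32S)$.

\begin{lemma}[Blocks]\label{lem:blocks}
There are $4k$ blocks, each a set of at most $S$ pairs, such that no index is used twice and the set $R$ of unused indices has the following properties.
\begin{enumerate}
\item $|R|\ge N/2$.
\item For every block and all $v,v'\in R$, the element $z_v-z_{v'}$ is a signed sum of the differences of that block.
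\item There are distinct $p_1,\ldots,p_s,p'_1,\ldots,p'_s\in R$, with $1\le s\le S+1$, such that $\sum_jz_{p_j}=\sum_jz_{p'_j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Build the blocks one after another.
As long as some pair of unused indices has a difference that is not a signed sum of the current block's differences, add that pair to the block.
The subset sums of a block's differences stay distinct, so a block has at most $S$ pairs.
Altogether at most $8kS\le N/2$ indices are used.
The second property is the stopping rule.

For the third, take $S+1$ disjoint pairs in $R$.
Since $2^{S+1}>|G|$, two subsets of these pairs have the same sum of differences.
So a nontrivial signed sum of the differences vanishes.
Orient the pairs in its support according to their signs.
\end{proof}

Now fix $y$, let $\kappa$ be uniformly random, and put $Y_v=y_{\kappa(v)}$.
Swapping the two values of $Y$ on a pair $t=(v,v')$ changes $\sum_vY_vz_v$ by $\gamma_t=(Y_{v'}-Y_v)d_t$.
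Divide the blocks into four families of $k$ blocks each.
For $u=1,\ldots,4$, let $\nu_u$ be the convolution of the measures $\frac12(\delta_0+\delta_{\gamma_t})$ over all pairs $t$ in family $u$.
For $x\in G$, define
\[
|x|_u=\Bigg(\frac1{|R|(|R|-1)}\sum_{\substack{v,v'\in R\\v\ne v'}}\big\|\nabla_{(Y_v-Y_{v'})x}*\nu_u\big\|_1^2\Bigg)^{1/2}.
\]
Then $|-x|_u=|x|_u$, and $|x+x'|_u\le|x|_u+|x'|_u$ by Minkowski's inequality.
Both $\nu_u$ and $|\cdot|_u$ are determined by the restriction of $\kappa$ to $[N]\setminus R$.
Let $Q_u=\sum_t|d_t|_u^2$, where the sum is over the pairs in family $u$.

\begin{lemma}[Smoothing]\label{lem:smooth}
$\E Q_u^2\le3200S^2$.
\end{lemma}
\begin{proof}
Number the pairs of the family $1,2,\ldots$, and let $\mathcal F_t$ record $\kappa$ on the first $t$ pairs.
Let $\nu^{(t)}$ be the convolution of the first $t$ factors of $\nu_u$, with $\nu^{(0)}=\delta_0$.
For distributions $\mu,\mu'$ with average $\bar\mu$, Pinsker's inequality gives
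\[
H(\bar\mu)-\tfrac12H(\mu)-\tfrac12H(\mu')=\tfrac12D(\mu\|\bar\mu)+\tfrac12D(\mu'\|\bar\mu)\ge\tfrac18\|\mu-\mu'\|_1^2.
\]
Applying this to $\nu^{(t-1)}$ and its translate by $\gamma_t$, we get
\[
H(\nu^{(t)})-H(\nu^{(t-1)})\ge\tfrac18\|\nabla_{\gamma_t}*\nu^{(t-1)}\|_1^2.
\]
Let $\Phi_t=\E[H(\nu^{(t)})-H(\nu^{(t-1)})\mid\mathcal F_{t-1}]$.
Given $\mathcal F_{t-1}$, pair $t$ receives a uniformly random ordered pair of the values of $\kappa$ not yet revealed.
Whatever the rest of $\kappa$ turns out to be, these values include $\kappa(R)$.
The ordered pairs from $\kappa(R)$ make up at least a fraction $\frac{|R|(|R|-1)}{N(N-1)}\ge\frac15$ of the possibilities.
Moreover, $\nu_u$ is the convolution of $\nu^{(t-1)}$ with a probability measure, so $\|\nabla_x*\nu^{(t-1)}\|_1\ge\|\nabla_x*\nu_u\|_1$ for all $x$.
Hence $\Phi_t\ge|d_t|_u^2/40$ for every $\kappa$, and $Q_u\le40\sum_t\Phi_t$.

Every entropy lies in $[0,S]$, so $\E[\sum_{t'\ge t}\Phi_{t'}\mid\mathcal F_{t-1}]\le S$ by telescoping.
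Since $\Phi_t$ is determined by $\mathcal F_{t-1}$,
\[
\E\Big(\sum_t\Phi_t\Big)^2\le2\,\E\sum_t\Phi_t\sum_{t'\ge t}\Phi_{t'}\le2S\,\E\sum_t\Phi_t\le2S^2.\qedhere
\]
\end{proof}

One of the $k$ blocks in family $u$ contributes at most $Q_u/k$ to $Q_u$.
Write $z_v-z_{v'}$ as a signed sum from that block and apply the Cauchy--Schwarz inequality.
This gives
\begin{equation}\label{eq:diff}
|z_v-z_{v'}|_u\le\sqrt{SQ_u/k}\qquad\text{for all }v,v'\in R.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Take the indices from Lemma~\ref{lem:blocks}, and put $\alpha_j=z_{p_j}$ and $\alpha'_j=z_{p'_j}$.
For $\beta,\beta'\in G^s$, let $\Lambda(\beta,\beta')$ be $\law(\cdot,y)$ for the list obtained from $z$ by placing $\beta$ at $p_1,\ldots,p_s$ and $\beta'$ at $p'_1,\ldots,p'_s$.
We have $\Lambda(\beta,\beta')=\Lambda(\beta',\beta)$, so the measure to be bounded is
\begin{equation}\label{eq:double}
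\tfrac12\big[\Lambda(\alpha,\alpha)-\Lambda(\alpha',\alpha)-\Lambda(\alpha,\alpha')+\Lambda(\alpha',\alpha')\big].
\end{equation}

We pass from $\alpha$ to $\alpha'$ by moving a carry along the coordinates.
Let $c_i=\sum_{j\le i}(\alpha_j-\alpha'_j)$ and
\[
\alpha^i=(\alpha'_1,\ldots,\alpha'_i,\ \alpha_{i+1}+c_i,\ \alpha_{i+2},\ldots,\alpha_s),\qquad0\le i\le s-1.
\]
Then $\alpha^0=\alpha$.
Also $\alpha^{s-1}=\alpha'$, because $c_s=0$.
So \eqref{eq:double} equals $\frac12\sum_{i,j=1}^{s-1}\Theta_{ij}$, where
\[
\Theta_{ij}=\Lambda(\alpha^{i-1},\alpha^{j-1})-\Lambda(\alpha^i,\alpha^{j-1})-\Lambda(\alpha^{i-1},\alpha^j)+\Lambda(\alpha^i,\alpha^j).
\]

The step from $\alpha^{i-1}$ to $\alpha^i$ changes only coordinates $i$ and $i+1$.
It changes them from $(a+c,b)$ to $(a,b+c)$, where $a=\alpha'_i$, $b=\alpha_{i+1}$, and $c=c_i$.
Suppose that these two coordinates receive the values $Y,Y'$ in random order.
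The distribution of their contribution before the step, minus its distribution after the step, is
\[
\tfrac12\big(\delta_{Ya+Y'b}-\delta_{Y'a+Yb}\big)*\big(\delta_{Yc}-\delta_{Y'c}\big),
\]
as one checks by expanding the product.
This is a translate of $\frac12\nabla_{(Y-Y')(a-b)}*\nabla_{(Y-Y')c}$.

To evaluate $\Theta_{ij}$, draw $\kappa$, and then independently swap its values with probability $1/2$ on each of $(p_i,p_{i+1})$, $(p'_j,p'_{j+1})$, and the pairs in the blocks.
The resulting permutation is still uniform.
Given $\kappa$, the swapped pairs contribute independently.
Put $\Delta=Y_{p_i}-Y_{p_{i+1}}$ and $\Delta'=Y_{p'_j}-Y_{p'_{j+1}}$, and put
\[
x_1=\alpha'_i-\alpha_{i+1},\qquad x_2=c_i,\qquad x_3=\alpha'_j-\alpha_{j+1},\qquad x_4=c_j.
\]
Then $\Theta_{ij}$ is the expectation over $\kappa$ of a translate of
\[
\tfrac14(\nabla_{\Delta x_1}*\nu_1)*(\nabla_{\Delta x_2}*\nu_2)*(\nabla_{\Delta'x_3}*\nu_3)*(\nabla_{\Delta'x_4}*\nu_4).
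\]
The norm of this measure is at most $\frac14$ times the product of the norms of its four factors.

Condition on $\kappa$ outside $R$.
The indices $p_i,p_{i+1},p'_j,p'_{j+1}$ receive four uniformly random distinct elements of $\kappa(R)$.
Since $|R|\ge8$, their joint distribution is pointwise at most twice that of two independent ordered pairs of distinct elements.
Applying the Cauchy--Schwarz inequality to each of the two pairs yields
\[
\|\Theta_{ij}\|_1\le\tfrac12\,\E\prod_{u=1}^4|x_u|_u.
\]
Each of $x_1,x_3$ is one of the differences in \eqref{eq:diff}, and each of $x_2,x_4$ is a sum of at most $s$ of them.
By the AM--GM inequality and Lemma~\ref{lem:smooth},
\[
\|\Theta_{ij}\|_1\le\frac{s^2S^2}{2k^2}\,\E\sqrt{Q_1Q_2Q_3Q_4}\le\frac{1600s^2S^4}{k^2}.
\]
So \eqref{eq:double} has norm at most $800s^4S^4/k^2\le10^6s^4S^6/N^2$.
\end{proof}

\section{Reduction to linear sketches}\label{sec:linear}

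The reduction of Li, Nguyen, and Woodruff~\cite{lnw14}, extended to strict turnstile streams in~\cite{ahlw16}, needs extremely long streams.
Hosseini, Lovett, and Yaroslavtsev~\cite{hly19} gave a Fourier-analytic reduction for modular updates, and Jiang, Liu, and Yu~\cite{jly26} treated integer streams of polynomial length.
We claim no novelty for this step.
To keep the paper self-contained, we prove the version that we need by the Fourier-analytic method.

\begin{theorem}\label{thm:reduction}
There is a constant $c$ such that the following holds for every constant $\eta\in(0,1)$.
If an $S$-bit algorithm solves a problem with probability $p$ on turnstile streams of length $O((nm)^c)$, then an $O(S\log(nm))$-bit linear sketch solves it with probability $p-2\eta$.
For nonnegative inputs, correctness on strict turnstile streams suffices.
\end{theorem}
\begin{proof}
We may assume $S\le n\log_2(2m+1)$, since otherwise the sketch can store $f$.
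For a large constant $C$, set
\begin{gather*}
r_0=\lceil16(S/\eta+1)\rceil,\qquad k=\lceil Cn\log(nm)\rceil,\qquad J=\lceil8k^2/\eta\rceil,\qquad t=\lceil k\log_2(4J)\rceil,\\
\theta=1/(16\pi mJ),\qquad A=\lceil r_0/\theta^2\rceil,\qquad q=\lceil r_0/\theta\rceil.
\end{gather*}
All of these, with $1/\theta$ in place of $\theta$, are polynomial in $k$ and $m$.
So we can choose $C$ such that $(k+1)(tA+1)^n\le2^k$.
We write $e(x)=e^{2\pi ix}$.
Distances on $\R/\Z$ are measured to the nearest integer, and $\|\cdot\|_\infty$ is the corresponding distance on $(\R/\Z)^n$.

\emph{The stream.}
Let $U$ be the distribution on $\Z^n$ with independent Binomial$(A,1/2)$ coordinates.
Insert independent vectors $W_1,\ldots,W_t\sim U$, one after another.
Then apply $f-\sum_jW_j$, moving each coordinate monotonically.
This stream has polynomial length, and it is strict if $f\ge0$.
Fix the read-only random string, and let $\sigma_j$ be the state of the algorithm after $W_j$.
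Given $\sigma=(\sigma_1,\ldots,\sigma_t)$, the vectors $W_j$ are independent.
The conditional distribution $\mu_j$ of $W_j$ depends only on $(\sigma_{j-1},\sigma_j)$, and
\[
\E D(\mu_j\|U)=I(W_j;\sigma_j\mid\sigma_{j-1})\le S.
\]
With probability at least $1-\eta$ we therefore have $\frac1t\sum_jD(\mu_j\|U)\le S/\eta$.
Fix such a $\sigma$, and let $\mu=\mu_1*\cdots*\mu_t$.

\emph{The large Fourier coefficients.}
Let $\hat\mu(\xi)=\E_{w\sim\mu}e(\langle\xi,w\rangle)$ and $\Gamma=\{\xi\in(\R/\Z)^n:|\hat\mu(\xi)|\ge2^{-t}\}$.
By the AM--GM inequality, $\frac1t\sum_j|\hat\mu_j(\xi)|\ge\frac12$ for $\xi\in\Gamma$.
Call $\xi_1,\ldots,\xi_r\in\Gamma$ \emph{separated} if each nontrivial signed sum of them has $\|\cdot\|_\infty>\theta$.
Following the proof of Chang's lemma~\cite{c02}, we show that $r<r_0$ for every separated list.

Suppose that $r=r_0$, and consider
\[
\Pi_j(w)=\prod_{l=1}^r\Big(1+\tfrac14\operatorname{Re}\big(\omega_{jl}\,e(\langle\xi_l,w\rangle)\big)\Big),
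\]
where $|\omega_{jl}|=1$ and $\omega_{jl}\hat\mu_j(\xi_l)=|\hat\mu_j(\xi_l)|$.
If $\|\xi\|_\infty>\theta$, then $|\hat U(\xi)|=\prod_i|\cos\pi\xi_i|^A\le e^{-A\theta^2}\le e^{-r}$.
Expanding the product gives $\E_U\Pi_j\le1+(5/4)^re^{-r}\le2$.
The variational formula for relative entropy and the bound $\ln(1+x)\ge x-x^2$ for $|x|\le\frac14$ give
\[
\sum_{l=1}^r\Big(\tfrac14|\hat\mu_j(\xi_l)|-\tfrac1{16}\Big)\le\E_{\mu_j}\ln\Pi_j\le D(\mu_j\|U)+\ln2.
\]
Averaging over $j$ gives $r_0/16\le S/\eta+\ln2$, a contradiction.

\emph{The sketch.}
Take a maximal separated list, and round each coordinate of each $\xi_l$ to a multiple of $1/q$, obtaining $\xi'_l$.
The sketch is $(\langle\xi'_l,f\rangle\bmod1)_{l\le r}$.
It lies in a group of size $q^r=2^{O(S\log(nm))}$.
By maximality, every $\xi\in\Gamma$ is within $2\theta$ of a signed sum of the $\xi'_l$.
So if $v\in\Z^n$ has sketch zero and $\|v\|_1\le2m$, then
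\[
|e(\langle\xi,v\rangle)-1|\le8\pi m\theta=\frac1{2J}\qquad\text{for all }\xi\in\Gamma.
\]

We claim that $\|\nabla_v*\mu\|_1\le\eta$ for such $v$.
The Fourier transform of $\nabla_v^{*k}*\mu$ is at most $(2J)^{-k}$ on $\Gamma$, and at most $2^{k-t}\le(2J)^{-k}$ off $\Gamma$.
The support of this measure has at most $(k+1)(tA+1)^n\le2^k$ points.
Hence $\|\nabla_v^{*k}*\mu\|_1\le J^{-k}$.
Fix $\varphi:\Z^n\to[-1,1]$, and let $F(j)=\E_{w\sim\mu}\varphi(w+jv)$.
The $k$th differences of $F$ are at most $J^{-k}$ in absolute value.
Let $P$ be the polynomial of degree less than $k$ that agrees with $F$ at $0,\ldots,k-1$.
By Newton's formula, $|P(j)|\le1+\binom jkJ^{-k}\le2$ for the integers $0\le j\le J$.
As in~\cite{ns94}, Markov's inequality for polynomials shows that $\lambda=\max_{[0,J]}|P'|$ satisfies $\lambda\le(2k^2/J)(2+\lambda/2)$.
Thus $|F(1)-F(0)|\le\lambda\le8k^2/J\le\eta$, which proves the claim.

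\emph{The decoder.}
Choose any $f'$ with $\|f'\|_1\le m$ that has the same sketch as $f$.
Draw $w\sim\mu$, and run the algorithm from state $\sigma_t$ on the updates $f'-w$.
By the claim, the distribution of $f'-w$ is within $\eta$ of that of $f-w$.
The random string and $\sigma$ are independent of $f$, so they can be part of the randomness of the sketch.
Discarding the bad values of $\sigma$ costs at most another $\eta$.
\end{proof}

\section{Reduced randomness}\label{sec:random}

The map $h$ of Algorithm~\ref{alg:table} is too large to store.
Our decoders use only the counters and never consult $h$, so Indyk's reordering argument~\cite{i06} applies.

\begin{lemma}\label{lem:nisan}
For constant $\eta>0$, CountTable can be implemented with $O(B\log^3(nm))$ bits in total, so that for every $f$ the distribution of the counters changes by at most $\eta$.
\end{lemma}
\begin{proof}
Generate $h$ by scanning $i=1,\ldots,n$ and placing item $i$ in a bucket chosen with probability proportional to its remaining capacity.
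Using $O(\log n)$ random bits per item changes the distribution by at most $\eta/2$.
For fixed $f$, a program that performs this scan and adds $f_i$ to $T_{h(i)}$ reads its random bits once and uses $w=O(B\log^2(nm))$ bits of space.
Nisan's generator~\cite{n92}, with a seed of $O(w\log n)$ bits, changes the distribution of its final state by at most $\eta/2$.
The counters do not depend on the order of the updates, so the same bound holds for the streaming algorithm.
That algorithm stores the seed and recomputes $h(i)$ when needed, by repeating the scan with the capacities alone.
\end{proof}

\section{Sums in insertion streams}\label{sec:sums}

We prove Theorem~\ref{thm:law} through a quantitative lower bound and a quantitative upper bound.

\subsection{Lower bound}

We use two standard facts about public-coin protocols with error $1/3$.
In {\sc Index}, Alice has a subset of $[u]$, and Bob must decide from one message whether it contains his element.
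The message needs $\Omega(u)$ bits~\cite{knr99}.
In {\sc Disjointness}, $t$ players have subsets of $[u]$ that are either pairwise disjoint, or pairwise disjoint except for one element common to all.
If the players speak once each, in order, then telling these cases apart takes $\Omega(u/t)$ bits in total~\cite{cks03}.
Both problems are used for special classes of sums in~\cite{bo10,bcwy16}.

\begin{lemma}\label{lem:lower}
Let $M$ be sufficiently large, $\eps\le1/3$, and $S\le M$.
Suppose that an $S$-bit algorithm $(1\pm\eps)$-approximates $g(f)$ with probability $2/3$ on insertion streams with $n=m=M^6$.
Then $K_g(3\eps,M)=O(S^3\log^2M)$.
\end{lemma}
\begin{proof}
The streams below have length $O(M^5)$, and each player passes on the state of the algorithm.
Note that $(1+\eps)/(1-\eps)\le1+3\eps$.

Let $0\le x,x'\le M^2$ be distinct, let $y=|x-x'|$, and let $u=CS$ for a large constant $C$.
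Alice inserts $y$ copies of each of her elements, and Bob inserts $\min(x,x')$ copies of his.
His item has frequency $x$ or $x'$ according to the answer, and the other items contribute between $0$ and $ug(y)$.
The algorithm cannot solve {\sc Index}, so
\begin{equation}\label{eq:index}
g(x')\le(1+3\eps)g(x)+O(S)\,g(|x'-x|).
\end{equation}
This gives \eqref{eq:A}.

Next let $y_1,\ldots,y_t\ge0$, with $t\le M$ and $\sum_jy_j\le M^2$, and let $u=CSt^2$.
Player $j$ inserts $y_j$ copies of each of her elements.
If the sets are disjoint, then $g(f)\le u\max_jg(y_j)$.
Otherwise $g(f)\ge g(\sum_jy_j)$.
The algorithm cannot solve {\sc Disjointness}, so
\begin{equation}\label{eq:disj}
g\Big(\sum_jy_j\Big)\le O(St^2)\max_jg(y_j).
\end{equation}

Let $a=\sum_j\sqrt{g(y_j)}$.
Sort the terms into $O(\log M)$ classes according to which interval $(2^{-l-1}a,2^{-l}a]$ contains $\sqrt{g(y_j)}$, for $0\le l<\lceil\log_2t\rceil$, with one more class for the smaller terms.
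In each class, the number of terms times the largest $\sqrt{g(y_j)}$ is at most $2a$.
By \eqref{eq:disj}, the value of $g$ at the sum of each class is $O(Sa^2)$.
Applying \eqref{eq:disj} to these sums gives $g(\sum_jy_j)=O(S^2a^2\log^2M)$.

Finally, for terms of both signs, apply this bound to the positive terms and to the absolute values of the negative terms.
Call the two totals $y\ge y'\ge0$.
By \eqref{eq:index}, $g(y-y')\le2g(y)+O(S)g(y')$.
This gives \eqref{eq:B} with $K=O(S^3\log^2M)$.
\end{proof}

\subsection{Upper bound}

Inequality \eqref{eq:B} says that $\sqrt g$ is close to a translation-invariant metric on the integers.
We run {\sf CountSketch} and measure its error in that metric.
The next lemma replaces the usual variance calculation.
It is in the spirit of the Varopoulos--Carne bound for random walks~\cite{c85}.

\begin{lemma}\label{lem:walk}
Let $d:\Z\to\R_{\ge0}$ be even and subadditive, with $d(0)=0$.
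Let $a_j$ be integers with $\sum_j|a_j|\le m$, and let $Z_j$ be independent Rademacher variables.
Then
\[
\E\,d\Big(\sum_jZ_ja_j\Big)^2\le4\ln(m+1)\sum_jd(a_j)^2.
\]
\end{lemma}
\begin{proof}
Let $b_j=(1+Z_j)/2$, $Y(b)=\sum_jb_ja_j$, and $V=\sum_jd(a_j)^2$.
The variable $Y$ takes at most $m+1$ values, so some value $y_0$ has probability at least $1/(m+1)$.
Flipping $b_j$ changes $\varphi(b)=d(Y(b)-y_0)$ by at most $d(a_j)$.
McDiarmid's inequality gives $1/(m+1)\le\Pr(\varphi=0)\le\exp(-2(\E\varphi)^2/V)$, and the Efron--Stein inequality gives $\operatorname{Var}\varphi\le V/4$.
Hence $\E\varphi^2\le V\ln(m+1)$.
Now $\sum_jZ_ja_j=Y(b)-Y(1-b)$, so $d(\sum_jZ_ja_j)\le\varphi(b)+\varphi(1-b)$.
Both terms have the distribution of $\varphi$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\eps\le1/2$ and $K=K_g(\eps,4m)<\infty$.
A linear sketch with $O(K^2\eps^{-2}\log^4(nm))$ bits gives a $(1\pm O(\eps\log n))$-approximation to $g(f)$, with probability $0.9$, for every $f\ge0$ with $\|f\|_1\le m$.
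\end{lemma}
\begin{proof}
Let $d(y)$ be the infimum of $\sum_j\sqrt{g(|y_j|)}$ over all ways of writing $y=\sum_jy_j$ with integers $|y_j|\le2m$.
This function is even and subadditive.
Suppose that $|y|\le2m$.
Order the terms by always choosing one whose sign is opposite to that of the current partial sum, when there is one.
All partial sums then lie in $[-2m,2m]$.
Deleting the stretches between equal partial sums leaves at most $4m$ terms.
So \eqref{eq:B} gives
\begin{equation}\label{eq:metric}
d(y)^2\le g(|y|)\le Kd(y)^2\qquad\text{for }|y|\le2m.
\end{equation}

\emph{Estimating the coordinates.}
Keep a {\sf CountSketch} with an odd number $O(\log n)$ of rows and $w=\lceil160K^2\eps^{-2}\ln(m+1)\rceil$ buckets per row.
Each row sends every item to an independent random bucket with an independent random sign.
The \emph{reading} of item $i$ in a row is its sign times its counter.
This equals $f_i$ plus a Rademacher sum of the other frequencies in its bucket.
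By Lemma~\ref{lem:walk}, \eqref{eq:metric}, and Markov's inequality, the reading is within $d$-distance
\[
\rho=\sqrt{40\ln(m+1)\,g(f)/w}
\]
of $f_i$ with probability at least $0.9$.
So, except with probability $1/\poly(n)$, this holds in a majority of the rows for every $i$.

Let $\hat f_i\in\{0,\ldots,m\}$ minimize the median $d$-distance to the readings of $i$.
Two majorities share a row, so $d(\hat f_i-f_i)\le2\rho$.
Using \eqref{eq:A} in both directions, and then \eqref{eq:metric}, we get
\[
|g(\hat f_i)-g(f_i)|\le\eps g(f_i)+4K^2\rho^2\le\eps g(f_i)+\eps^2g(f).
\]
Keep the $\lceil\eps^{-2}\rceil$ largest of the values $g(\hat f_i)$, set the others to zero, and call the resulting vector $\hat g$.
The $\ell_2$ error on the kept coordinates is $O(\eps g(f))$.
If any coordinate is dropped, then some kept coordinate has $g(f_j)\le\eps^2g(f)$, and its estimate is at most $3\eps^2g(f)$.
So every dropped coordinate has $g(f_i)\le8\eps^2g(f)$, and the squares of these values add up to at most $8\eps^2g(f)^2$.
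Therefore
\begin{equation}\label{eq:l2l1}
\big\|\hat g-(g(f_i))_i\big\|_2=O(\eps g(f)).
\end{equation}

\emph{Estimating the sum.}
We use the recursive sketch of Braverman and Ostrovsky~\cite{bo13}.
Let $f^0=f$ and $f^{\ell+1}_i=b^\ell_if^\ell_i$, where the $b^\ell_i$ are independent fair bits.
For $L=\lceil\log_2(100n)\rceil$ we have $f^L=0$ with probability at least $0.99$.
In that case, by telescoping,
\[
g(f)=\sum_{\ell<L}2^\ell\sum_i(1-2b^\ell_i)\,g(f^\ell_i).
\]
Keep an independent {\sf CountSketch} of each $f^\ell$, and output this expression with $\hat g^\ell_i$ in place of $g(f^\ell_i)$.
With probability at least $0.99$, all the levels satisfy \eqref{eq:l2l1}.
The bits $b^\ell$ are independent of $f^\ell$ and $\hat g^\ell$.
So the expected absolute error from level $\ell$, on the event that it satisfies \eqref{eq:l2l1}, is $2^\ell O(\eps)\,\E g(f^\ell)=O(\eps g(f))$.
Markov's inequality completes the proof of correctness.
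There are $O(w\log^2n)$ counters, each kept modulo $2m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
The class of functions $m^{o(1)}$ is closed under products and under polynomial changes of the variable, and it contains $\log m$.
Lemma~\ref{lem:lower} therefore shows that the first statement implies the second.
If the second holds, then Lemma~\ref{lem:upper}, with $\eps$ reduced by a factor $O(\log m)$, gives a linear sketch with $m^{o(1)}$ bits for any desired accuracy $m^{-o(1)}$.
Approximating $g(f)$ is a symmetric problem, so Theorem~\ref{thm:linear} and Lemma~\ref{lem:nisan} give the third statement.
The third implies the first.
\end{proof}

The same two lemmas give the analogous law with polylogarithmic functions in place of subpolynomial ones.
They also cover general turnstile streams and even functions $g:\Z\to\R_{\ge0}$, which is the setting of~\cite{bcwy16}.
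There one lets $x,x'$ range over $[-M,M]$ in \eqref{eq:A}, allows Bob to make deletions, and chooses $\hat f_i$ in $[-m,m]$.
The proofs are otherwise unchanged.

\end{document}
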